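\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,microtype}
\usepackage[margin=28mm]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate,1]{label=\textup{(\roman*)},leftmargin=2.6em,itemsep=3pt,topsep=5pt}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Zc}{\mathcal Z}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Fc}{\mathcal F}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\tr}{\mathsf T}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}
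\DeclareMathOperator{\sr}{sr}
\DeclareMathOperator{\Max}{Max}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\id}{id}

\title[Two equations and Serre's problem over division rings]{Reduction to two equations and Serre's problem for skew polynomials over division rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $D$ be a division ring with an automorphism $\sigma$. We prove that
$D[x_1,\ldots,x_n;\sigma]$ has stable range two for every $n\ge1$,
provided that $D[t;\sigma]$ has infinite center and satisfies no
polynomial identity. Thus any system with a Nullstellensatz certificate
can be reduced to two equations that still have one. For central
variables, the only hypothesis is that $D$ be infinite-dimensional over
its center, which may be finite. We deduce that, over \emph{every}
division ring $D$, finitely generated projective
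$D[x_1,\ldots,x_n]$-modules of rank at least two are free. We also show
that if $D$ is infinite-dimensional over an infinite center, then every
algebraic set over $D$, in any number of variables, is the zero set of
two polynomials.
\end{abstract}
\maketitle

\section{Introduction and main results}\label{sec:intro}

Over an algebraically closed field, polynomials $f_1,\ldots,f_r$ without
a common zero admit a certificate $\sum g_jf_j=1$. Two further classical
results describe such systems. Every algebraic set in $n$-space can be
defined by $n$ equations \cite{EE}, and a point cannot be defined by
fewer. Moreover, by the Quillen--Suslin solution of Serre's problem, a
system with a certificate is a column of an invertible matrix. This
paper studies both questions over a division ring.

The existence of certificates over division rings is now well
understood. Building on Amitsur and Small \cite{AS}, Alon and Paran
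\cite{AP} proved the Nullstellensatz in central variables over the
quaternions, and Aryapoor \cite{Ary} determined all division rings over
which it holds. Hoang, Thieu, and Toan \cite{HTT} extended his criterion
to commuting skew variables. Paran \cite{Par} showed that algebraic
closedness in one variable is not sufficient. These results do not
address the number of equations needed or the completion of a system to
an invertible matrix.

Serre's problem over a division ring $D$ is older. Ojanguren and
Sridharan \cite{OS} found a nonfree projective ideal in $D[x,y]$ for
every noncommutative $D$, so one can only ask for freeness in rank at
least two. Suslin \cite{Sus} proved this when $D$ is finite-dimensional
over its center, and Stafford \cite{St80} treated division rings with
infinite center. For related results on quantum polynomial rings, see
Artamonov \cite{Art}. To our knowledge, the case of a noncommutative
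division ring with finite center has remained open. We settle it by
proving a stronger statement about the reduction of systems of equations.

\subsection{Notation and the condition on the center}
Rings have an identity, and modules are left modules unless we say
otherwise. For a division ring $D$ with an automorphism $\sigma$, put
\[
R_n=R_n(D,\sigma)=D[x_1,\ldots,x_n;\sigma],\qquad
x_ix_j=x_jx_i,\qquad x_id=\sigma(d)x_i,
\]
with $R_0=D$, and put $A=D[t;\sigma]$. These rings are Noetherian
domains. The rank of an $R_n$-module is its dimension after extending
scalars to the division ring of fractions. We write $Z(\Lambda)$ for the
center of a ring $\Lambda$, and call $D$ \emph{centrally finite} if
$[D:Z(D)]<\infty$. A \emph{PI ring} is a ring satisfying a polynomial
identity. By Kaplansky's theorem, $D$ is PI exactly when it is centrally
finite.

For a column $v=(f_1,\ldots,f_r)^\tr$ over $\Lambda$, let
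$\gen v=\sum_j\Lambda f_j$. The set of maximal left ideals containing
$\gen v$ is denoted by $\Max(f_1,\ldots,f_r)$. An \emph{admissible point}
is a tuple $(a_i)\in D^n$ with $\sigma(a_j)a_i=\sigma(a_i)a_j$ for all
$i,j$. It is a \emph{zero} of $f\in R_n$ if $f$ lies in the maximal left
ideal $\sum_iR_n(x_i-a_i)$. The \emph{weak Nullstellensatz holds} for
$R_n$ if there are no other maximal left ideals. The pairs $(D,\sigma)$
with this property are characterized in \cite[Theorem~1.2]{HTT}.

\begin{definition}\label{def:main}
\begin{enumerate}
\item A column $v$ is \emph{unimodular} if $\gen v=\Lambda$.
\item We write $\sr\Lambda\le2$ if, for every unimodular $(a,b,c)^\tr$,
there are $\lambda,\mu\in\Lambda$ such that
$(a+\lambda c,\,b+\mu c)^\tr$ is unimodular. The \emph{stable range}
$\sr\Lambda$ equals $2$ if, in addition, some unimodular pair cannot be
shortened in this way.
\item The pair $(D,\sigma)$ satisfies \emph{condition $\Zc$} if the
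center of $A=D[t;\sigma]$ is infinite.
\end{enumerate}
\end{definition}

Condition $\Zc$ always holds for $\sigma=\id$, since $t$ is then central.
More generally, it holds if a positive power of $\sigma$ is inner, by
\cite[Lemma~7.4]{HTT}. It also holds if $Z(D)^\sigma$ is infinite, and
hence for every pair in characteristic zero.

\subsection{The main results}

\begin{theorem}[Stable range]\label{thm:sr}
Suppose that $(D,\sigma)$ satisfies $\Zc$ and that $D[t;\sigma]$ is not
PI. Then
\[
\sr R_n(D,\sigma)=2\qquad\text{for every }n\ge1.
\]
In particular, if $D$ is any division ring that is not centrally finite,
then $\sr(D\otimes_{Z(D)}C)\le2$ for every commutative $Z(D)$-algebra $C$.
\end{theorem}

The bound does not involve the number of variables or the dimension of
$C$. The complementary PI case of Serre's problem yields to Suslin's
method, and the two cases together give the following theorem.

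\begin{theorem}[Serre's problem]\label{thm:serre}
If $(D,\sigma)$ satisfies $\Zc$, then every finitely generated projective
$R_n(D,\sigma)$-module of rank at least two is free. In particular, this
holds for $D[x_1,\ldots,x_n]$ for every division ring $D$ and every $n$.
\end{theorem}

These theorems sharpen the certificate form of the weak Nullstellensatz.

\begin{corollary}\label{cor:null}
Suppose that $(D,\sigma)$ satisfies $\Zc$ and that the weak
Nullstellensatz holds for $R_n$. For $f_1,\ldots,f_r\in R_n$ with $r\ge3$,
the following are equivalent.
\begin{enumerate}
\item The polynomials $f_1,\ldots,f_r$ have no common zero.
\item The column $(f_1,\ldots,f_r)^\tr$ is a column of a matrix in
$\mathrm{GL}_r(R_n)$.
\end{enumerate}
If $D[t;\sigma]$ is not PI, they are also equivalent to:
\begin{enumerate}[start=3]
\item For some $\lambda_j,\mu_j\in R_n$, the two polynomials
$f_1+\sum_{j\ge3}\lambda_jf_j$ and $f_2+\sum_{j\ge3}\mu_jf_j$ have no
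common zero.
\end{enumerate}
\end{corollary}

For central variables and an infinite center, the reduction to two
equations extends to systems that do have zeros, and the multipliers can
be chosen constant.

\begin{theorem}[Two equations]\label{thm:two}
For a division ring $D$ with infinite center, the following are
equivalent.
\begin{enumerate}
\item $D$ is not centrally finite.
\item For all $n\ge1$, $r\ge2$, and $f_1,\ldots,f_r\in D[x_1,\ldots,x_n]$,
there are $\lambda_j,\mu_j\in D$ such that
\[
\Max\Bigl(f_1+\sum_{j\ge3}\lambda_jf_j,\ f_2+\sum_{j\ge3}\mu_jf_j\Bigr)
=\Max(f_1,\ldots,f_r).
\]
\item There is an integer $r$ such that, for every $n$, some
$g_1,\ldots,g_r\in D[x_1,\ldots,x_n]$ satisfy
$\Max(g_1,\ldots,g_r)=\Max(x_1,\ldots,x_n)$.
\end{enumerate}
When these conditions hold, the zero set of every left ideal of
$D[x_1,\ldots,x_n]$ is the zero set of two of its elements.
\end{theorem}

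For central variables, Theorems~\ref{thm:sr} and~\ref{thm:serre} overlap
with \cite{Sus,St80} when $D$ is centrally finite or has infinite center,
and we claim no priority in those cases. The contributions are the
removal of every hypothesis on the center of $D$, the extension to skew
variables, and Theorem~\ref{thm:two}. Two cases are not treated here:
pairs for which $Z(D)^\sigma$ is finite and no positive power of $\sigma$
is inner, and Theorem~\ref{thm:two} for a finite center.

\subsection{Outline of the proof}
We first take the multipliers $\lambda,\mu$ to be free noncommuting
variables. Differentiating a syzygy between $a+\lambda c$ and $b+\mu c$
shows that these two elements generate $c$ in the fiber over every
central prime. Finitely many identities record this fact, and they can be
specialized when the center is infinite. This gives Theorem~\ref{thm:two}.

For Theorem~\ref{thm:sr}, we apply this result over the division ring of
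fractions of $A$, whose center is infinite even if that of $D$ is not.
The denominators are then removed in two stages. The first stage, which
adapts Stafford's argument for Weyl algebras \cite{St78}, leaves only a
central denominator. In the second, we join two partial solutions by a
path in an auxiliary variable and choose a point of this path by the
Chinese remainder theorem.

Section~\ref{sec:free} collects the facts on free fields, and
Section~\ref{sec:generic} treats generic multipliers.
Sections~\ref{sec:descent} and~\ref{sec:path} carry out the two stages
just described. Section~\ref{sec:PI} deals with PI rings. The main results
are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:examples}
contains examples.

\section{Free fields and specialization}\label{sec:free}

Let $Q$ be a division ring with center $k$. Let
$\Fc=Q_k\langle y_1,y_2\rangle$ be the coproduct over $k$ of $Q$ and the
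free algebra $k\langle y_1,y_2\rangle$, and let $E$ be its universal
division ring of fractions. A square matrix over $\Fc$ is \emph{full} if
it does not factor through a free module of smaller rank. We use the
following results of Cohn; see \cite[Chapter~7]{CohnFIR} and
\cite[Chapters~4--6]{CohnSF}.

\begin{enumerate}[label=\textup{(F\arabic*)}]
\item\label{F1} The ring $E$ is the universal localization of $\Fc$ at
the full matrices. These are exactly the matrices that become invertible
over $E$, and each element of $E$ is an entry of the inverse of one of
them. The center of $E$ is $k$.
\item\label{F2} Each evaluation $\Fc\to Q$, $y_i\mapsto\lambda_i$, extends
to a homomorphism $O\to Q$, where $O\supseteq\Fc$ is a local subring of
$E$ and the kernel is the maximal ideal of $O$.
\item\label{F3} If $k$ is infinite and $[Q:k]=\infty$, then each full
matrix becomes invertible under some evaluation. This is the
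specialization lemma, which rests on Amitsur's work \cite{Ami}.
\end{enumerate}

An \emph{order} in $Q$ means a left and right Ore subring with division
ring of fractions $Q$. The ring $Q$ itself is allowed. We need one more
result, a special case of \cite[Theorem~2]{Chuang}.

\begin{enumerate}[label=\textup{(F\arabic*)},start=4]
\item\label{F4} If $B$ is an order in $Q$, then an element of $\Fc$ that
vanishes on $B^2$ vanishes on $Q^2$.
\end{enumerate}

\begin{lemma}\label{lem:der}
For any $e_1,e_2\in E$, there is a derivation $\partial$ of $E$ with
$\partial(Q)=0$ and $\partial y_i=e_i$.
\end{lemma}
\begin{proof}
Map $\Fc$ to $E[\epsilon]/(\epsilon^2)$ by the inclusion on $Q$ and
$y_i\mapsto y_i+e_i\epsilon$. The image of a full matrix is invertible
modulo $\epsilon$, hence invertible. By \ref{F1}, the map extends to $E$.
The extension has the form $e\mapsto e+(\partial e)\epsilon$, and
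$\partial$ is the required derivation.
\end{proof}

\begin{lemma}[Specialization in an order]\label{lem:spec}
Suppose that $[Q:k]=\infty$ and that $B$ is an order in $Q$ with infinite
center. Each finite subset of $E$ lies in a subring $O\supseteq\Fc$
admitting a homomorphism $O\to Q$ that fixes $Q$ and sends $y_1,y_2$
into $B$.
\end{lemma}
\begin{proof}
By \ref{F1} and the formation of diagonal sums, the given elements are
entries of $N^{-1}$ for a single full matrix $N$. It suffices to find
$\lambda\in B^2$ with $N(\lambda)$ invertible. Indeed, $N$ is then
invertible over the local ring $O$ of \ref{F2}.

By adjoining an identity block and performing elementary operations over
$\Fc$, we may assume that the entries of $N$ have degree at most one in
$y_1,y_2$. Let $r$ be the largest rank of $N(\lambda)$ for
$\lambda\in B^2$. Translate the variables by a point of $B^2$ attaining
this rank, and multiply by invertible matrices over $Q$, to obtain
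\[
N(y)=\begin{pmatrix}I_r&0\\0&0\end{pmatrix}
+\begin{pmatrix}L_{11}(y)&L_{12}(y)\\L_{21}(y)&L_{22}(y)\end{pmatrix},
\]
with the $L_{ij}$ homogeneous of degree one.

Let $s$ be a central variable and let $\mu\in Q^2$. The matrix $N(s\mu)$
can be diagonalized over the principal ideal domain $Q[s]$. Its rank at
$s=\tau\in k$ is therefore at most its rank over $Q(s)$, with equality
for all but finitely many $\tau$. Expanding the Schur complement in
$Q[[s]]$ shows that the rank over $Q(s)$ is $r$ exactly when
\begin{equation}\label{eq:schur}
L_{22}(\mu)=0,\qquad
L_{21}(\mu)L_{11}(\mu)^jL_{12}(\mu)=0\quad(j\ge0).
\end{equation}
If $\mu\in B^2$, the rank is at most $r$ at each of the infinitely many
$\tau\in Z(B)\subseteq k$, so \eqref{eq:schur} holds. By \ref{F4}, it then
holds for all $\mu\in Q^2$. Taking $s=1$, we see that $N(\mu)$ has rank at
most $r$ for all $\mu\in Q^2$. By \ref{F3}, $r$ is the size of $N$.
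\end{proof}

\section{Generic multipliers}\label{sec:generic}

For a prime ideal $\fp$ of a commutative ring, let $\kappa(\fp)$ denote
its residue field.

\begin{proposition}\label{prop:generic}
Let $Q$ be a division ring of infinite dimension over its center $k$, and
let $B$ be an order in $Q$ with infinite center. Let $C$ be a finitely
generated commutative $k$-algebra, and let $a,b,c\in Q\otimes_kC$. There
are $\lambda,\mu\in B$ such that, for every $\fp\in\Spec C$, the image of
$c$ in $Q\otimes_k\kappa(\fp)$ lies in the left ideal generated by the
images of $a+\lambda c$ and $b+\mu c$. Consequently,
\begin{equation}\label{eq:samemax}
\Max(a+\lambda c,\,b+\mu c)=\Max(a,b,c).
\end{equation}
\end{proposition}
\begin{proof}
Let $E$ be as in Section~\ref{sec:free}. In $E\otimes_kC$, put
$a'=a+y_1c$ and $b'=b+y_2c$.

\step{Step 1: Differentiate a syzygy.}
Fix $\fp$, and put $S=E\otimes_k\kappa(\fp)$ and $I=Sa'+Sb'$. The ring $S$
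is simple because $Z(E)=k$. It is Noetherian because it is a central
localization of a quotient of a polynomial ring over $E$. In particular,
$S^2$ does not embed in $S$, so there is a relation
\begin{equation}\label{eq:syz}
h_1a'+h_2b'=0,\qquad (h_1,h_2)\in S^2\setminus\{0\}.
\end{equation}
By symmetry, assume $h_1\ne0$. Given $e\in E$, use Lemma~\ref{lem:der} to
choose $\partial$ with $\partial y_1=e$ and $\partial y_2=0$. It is
$k$-linear, so it extends to $S$ as $\partial\otimes\id$. The extension
kills $a,b,c$. Applying it to \eqref{eq:syz} gives
\[
h_1ec=-(\partial h_1)a'-(\partial h_2)b'\in I.
\]
This holds for every $e\in E$, and $\kappa(\fp)$ is central. Hence
$Sh_1Sc\subseteq I$. Since $Sh_1S=S$, we obtain $c\in I$.

\step{Step 2: Retain finitely many identities.}
Clearing denominators, we find for each $\fp$ an element
$g_\fp\in C\setminus\fp$ such that
\begin{equation}\label{eq:cert}
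g_\fp c\in(E\otimes_kC)a'+(E\otimes_kC)b'+E\otimes_k\fp.
\end{equation}
Put $U_\fp=V(\fp)\setminus V(g_\fp)\subseteq\Spec C$. The complement of
$U_\fp$ in $V(\fp)$ is a proper closed subset of $V(\fp)$. By Noetherian
induction, finitely many of the sets $U_\fp$ cover $\Spec C$.

\step{Step 3: Specialize.}
Write out the memberships \eqref{eq:cert} for these finitely many primes.
The resulting identities involve only finitely many elements of $E$.
Choose $O\to Q$ for these elements by Lemma~\ref{lem:spec}, and let
$\lambda,\mu\in B$ be the images of $y_1,y_2$. The induced map
$O\otimes_kC\to Q\otimes_kC$ gives
\[
g_\fp c\in(Q\otimes_kC)(a+\lambda c)+(Q\otimes_kC)(b+\mu c)+Q\otimes_k\fp.
\]
For $\mathfrak q\in U_\fp$, the ideal $\fp$ maps to zero in
$\kappa(\mathfrak q)$ and $g_\fp$ maps to a unit. This proves the first
assertion.

Finally, let $J$ be a maximal left ideal containing $a+\lambda c$ and
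$b+\mu c$, and let $W=(Q\otimes_kC)/J$. By Schur's lemma, $W$ is a module
over $Q\otimes_k\kappa(\fp)$, where $\fp$ is its annihilator in $C$. The
first assertion shows that $c$ kills $1+J$. Hence $J$ contains $c$, and
then also $a$ and $b$. The other inclusion in \eqref{eq:samemax} is clear.
\end{proof}

\section{Descent to a simple principal ideal domain}\label{sec:descent}

\subsection{Pairing left and right syzygies}
In this subsection, $T$ is a simple ring that is a principal left and
right ideal domain, and $Q$ is its division ring of fractions. The
induction in the next lemma and the use of syzygies in
Proposition~\ref{prop:descent} follow Stafford \cite{St78}.

\begin{lemma}\label{lem:stafford}
Let $\Phi:T^p\to T^N$ be right $T$-linear, and put $X=\sum_fT\Phi(f)$. Let
$M$ be a left submodule of $X$ such that $X/M$ is torsion. For every
$0\ne\tau\in T$, there is $f\in T^p$ with $X=M+T\tau\Phi(f)$.
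\end{lemma}
\begin{proof}
We first show that $X_\tau=\sum_fT\tau\Phi(f)$ equals $X$. Both are
subbimodules of $T^N$. The quotient $X/X_\tau$ is finitely generated on
the right. It is torsion on the left, being generated by torsion elements
over an Ore domain. Some nonzero element of $T$ therefore kills a finite
set of right generators, and hence kills $X/X_\tau$. The left annihilator
of $X/X_\tau$ is thus a nonzero two-sided ideal, and $X_\tau=X$.

The module $X/M$ has finite length. We use induction on this length, for
all $\tau$ at once. The case $M=X$ is trivial. Otherwise, choose $f$ with
$\tau\Phi(f)\notin M$. It suffices to prove the assertion for a nonzero
left multiple of $\tau$. We may therefore assume that $M'/M$ is simple,
where $M'=M+T\tau\Phi(f)$. Choose $\tau'\ne0$ with
$\tau'\tau\Phi(f)\in M$. By induction, there is $f'$ such that
$X=M'+T\tau'\tau\Phi(f')$.

Put $M''=M+T\tau'\tau\Phi(f')$. Both
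\[
M+T\tau\Phi(f')\qquad\text{and}\qquad M+T\tau\Phi(f+f')
\]
contain $M''$, so we are done if $M''=X$. If not, the equality
$M'+M''=X$ shows that $M''$ is maximal and that $\tau\Phi(f)\notin M''$.
Then one of $\tau\Phi(f')$ and $\tau\Phi(f+f')$ lies outside $M''$, and
the corresponding displayed submodule is $X$.
\end{proof}

\begin{lemma}\label{lem:pairing}
Let $\Gamma=T[z]$ be a polynomial ring in finitely many central
variables. Let $v$ be a column and $h$ a row of length two over $\Gamma$,
with $hv=\rho_0\in T\setminus\{0\}$. For every $0\ne\rho\in T$, there are
a row $\ell$ and a column $w$ over $\Gamma$ such that
\begin{equation}\label{eq:pairing}
\ell v=0,\qquad hw=0,\qquad \ell w\in1+\Gamma\rho.
\end{equation}
\end{lemma}
\begin{proof}
\emph{Step 1: Write $1$ as a sum of pairings.}
The matrix $\Pi=I_2-v\rho_0^{-1}h$ over $Q[z]$ satisfies $\Pi v=0$,
$h\Pi=0$, and $\Pi^2=\Pi$. Choose nonzero $\tau_1,\tau_2\in T$ such that
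$\tau_1\Pi$ and $\Pi\tau_2$ have entries in $\Gamma$. The rows of
$\tau_1\Pi$ annihilate $v$, the columns of $\Pi\tau_2$ are annihilated by
$h$, and their products are the entries of $\tau_1\Pi\tau_2$.

Put $K=Z(T)$. As $T$ is simple, the two-sided ideal of $\Gamma$ generated
by these entries is $T\otimes_K\fa$ for an ideal $\fa$ of $K[z]$. If $\fa$
were proper, we would have $I_2=v\rho_0^{-1}h$ over the nonzero Noetherian
ring $Q\otimes_K(K[z]/\fa)$. A free module of rank two would then embed
in a free module of rank one, which is impossible. Hence there are rows
$\ell_i$ and columns $w_i$ over $\Gamma$ with
\[
\ell_iv=0,\qquad hw_i=0,\qquad \sum_{i=1}^p\ell_iw_i=1.
\]

\step{Step 2: Pass to a single pairing.}
For $f\in T^p$, put $w(f)=\sum_jw_jf_j$ and
\[
\Phi(f)=\bigl(\ell_1w(f),\ldots,\ell_pw(f)\bigr)\in\Gamma^p.
\]
These tuples have bounded degree in $z$, so $\Phi$ is a right $T$-linear
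map into a bimodule isomorphic to $T^N$. Put $X=\sum_fT\Phi(f)$ and
$M=X\cap(\Gamma\rho)^p$. Then $X/M$ embeds in $(T/T\rho)^N$ and is
torsion. By Lemma~\ref{lem:stafford}, $X=M+T\Phi(f)$ for some $f$.

Put $w=w(f)$. Apply the last equality to the image under $\Phi$ of the
$i$th standard basis vector, and take the $i$th component. This gives
$\theta_i\in T$ with $\ell_iw_i\equiv\theta_i\ell_iw\pmod{\Gamma\rho}$.
Summing over $i$ proves \eqref{eq:pairing} with
$\ell=\sum_i\theta_i\ell_i$.
\end{proof}

\subsection{Application to skew polynomials}
Let $n\ge1$, and regard $A=D[t;\sigma]$ as a subring of $R_n$ by setting
$t=x_1$. The elements $z_j=t^{-1}x_j$ are central in $R_n[t^{-1}]$, and
\begin{equation}\label{eq:chart}
R_n[t^{-1}]=A[t^{-1}][z_2,\ldots,z_n].
\end{equation}
In particular, $Z(A)\subseteq Z(R_n)$. Let $\Sc_0$ be the set of elements
of $Z(A)$ with constant term $1$, and put
\[
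\Sc=\{t^ig:i\ge0,\ g\in\Sc_0\},\qquad T=\Sc^{-1}A.
\]
Every $d\in\Sc$ is \emph{normal} in $A$ and in $R_n$, meaning that the
left and right ideals it generates coincide. By \eqref{eq:chart},
$\Sc^{-1}R_n=T[z_2,\ldots,z_n]$.

\begin{lemma}\label{lem:A}
\begin{enumerate}
\item $Z(A)$ is a principal ideal domain.
\item $T$ is a simple ring and a principal left and right ideal domain.
\item For $0\ne\rho\in T$, the natural map $A\to T/T\rho$ is surjective.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) For $f,g\in Z(A)$ with $g\ne0$, write $f=qg+r$ with $\deg r<\deg g$.
Conjugation by $t$ or by an element of $D^\times$ preserves degrees and
fixes $f$ and $g$. By uniqueness of division, it fixes $q$ and $r$. Thus
$q,r\in Z(A)$, and $Z(A)$ is Euclidean.

(ii) The ring $A$ is a principal left and right ideal domain, and so is
its localization $T$. Write a nonzero ideal of $A$ as $Agt^i$, where $g$
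has constant term $1$. Since $t$ is normal, $Ag$ is also an ideal. For
$d\in D$, comparing degrees gives $gd=d'g$ and $gt=(\alpha t+\beta)g$ with
$d',\alpha,\beta\in D$. Comparing the lowest terms gives $d'=d$,
$\beta=0$, and $\alpha=1$. Hence $g\in\Sc_0$. Every nonzero ideal of $A$
therefore meets $\Sc$, and $T$ is simple.

(iii) We may assume $\rho\in A$. The image of $A$ is then a quotient of
$A/A\rho$, so it has finite dimension over $D$. Each element of $\Sc$ acts
on this image injectively and semilinearly, hence bijectively. The image
is therefore a $T$-submodule, and it contains the class of $1$.
\end{proof}

\begin{proposition}\label{prop:descent}
Suppose that $\Zc$ holds and that $A$ is not PI. Let $\Lambda$ be $R_n$ or
$R_n[s]$, with $s$ central. Let $v\in\Lambda^2$ and $c\in\Lambda$, and
suppose that the three entries of $(v,c)$ generate $\Sc^{-1}\Lambda$ as a
left ideal. Then there is $w\in\Lambda^2$ such that the left ideal
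$\gen{v+wc}$ of $\Lambda$ meets $\Sc$.
\end{proposition}
\begin{proof}
Write $\Gamma=\Sc^{-1}\Lambda=T[z]$, where the list $z$ includes $s$ if
$s$ is present. The division ring of fractions $Q$ of $A$ is not centrally
finite, and $A$ is an order in $Q$ with infinite center. By
Proposition~\ref{prop:generic}, after adding $w_0c$ to $v$ for some
$w_0\in A^2$, we may assume that $v$ is unimodular over $Q[z]$. Clearing
denominators gives a row $h$ over $\Gamma$ with
$hv=\rho_0\in T\setminus\{0\}$. By the Ore condition, there is
$0\ne\rho\in T$ with $\rho c\in\Gamma\rho_0$. Choose $\ell$ and $w$ as in
\eqref{eq:pairing}.

We may arrange that $w\in\Lambda^2$. To see this, write $w=w'd^{-1}$ with
$w'\in\Lambda^2$ and $d\in\Sc$. By Lemma~\ref{lem:A}(iii), there is
$f\in A$ with $f-d^{-1}\in T\rho$. Then $hw'f=0$ and
$\ell w'f-\ell w\in\Gamma\rho$, so $w'f$ also satisfies
\eqref{eq:pairing}.

Now put $v'=v+wc$. We have
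\[
hv'=\rho_0,\qquad \ell v'=\ell wc\in c+\Gamma\rho c\subseteq c+\Gamma\rho_0.
\]
The left ideal of $\Gamma$ generated by $v'$ thus contains $c$. It then
contains the entries of $v$, so it equals $\Gamma$. Clearing denominators
finishes the proof.
\end{proof}

\section{Removing the central denominator}\label{sec:path}

The condition $\sr\le2$ passes to quotient rings, finite products, and
directed unions, and it can be tested modulo a nilpotent ideal. It also
passes to matrix rings, by Vaserstein's theorem \cite{Vas71}.

\begin{lemma}\label{lem:fibers}
Suppose that $A$ is not PI, and that $\sr D'[z_2,\ldots,z_n]\le2$ for every
division ring $D'$ that is not centrally finite. Then
$\sr(R_n/gR_n)\le2$ for every $g\in\Sc_0\setminus\{1\}$.
\end{lemma}
\begin{proof}
The ring $A$ is a free module of finite rank over the central polynomial
ring $D[g]$. Since $A$ is not PI, neither is $D$.

As $g$ has constant term $1$, the element $t$ is invertible modulo $g$.
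By \eqref{eq:chart},
\[
R_n/gR_n=(A/gA)[z_2,\ldots,z_n].
\]
The ring $A/gA$ is Artinian. Modulo its nilpotent radical, it is a finite
product of matrix rings over division rings $D'$. Each of these matrix
rings contains $D$, so no $D'$ is centrally finite. The hypothesis and the
properties listed above give the assertion.
\end{proof}

\begin{proposition}\label{prop:sr}
If $\Zc$ holds and $A$ is not PI, then $\sr R_n\le2$ for all $n\ge0$.
\end{proposition}
\begin{proof}
We use induction on $n$, for all such pairs $(D,\sigma)$ simultaneously.
The case $n=0$ is clear. Let $n\ge1$ and $R=R_n$. The pairs $(D',\id)$
with $D'$ not centrally finite are covered by the induction hypothesis,
so Lemma~\ref{lem:fibers} is available.

Let $v\in R^2$ and $c\in R$, with $(v,c)$ unimodular. A
\emph{$c$-modification} of $v$ is a column $v+wc$ with $w\in R^2$. We must
find one that is unimodular. For any $c$-modification $u$, the module
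$M(u)=R/\gen u$ is generated by the class of $c$.

Call $u$ \emph{good modulo} a normal element $d$ if $\gen u+dR=R$, or
equivalently if $M(u)=dM(u)$. This depends only on $u$ modulo $dR$. If $u$
is good modulo $d$, then the class of $dc$ generates $M(u)$. Thus $(u,dc)$
is unimodular, and all $dc$-modifications of $u$ remain good modulo $d$.

\step{Step 1: Remove the variable $t$.}
Since $R/tR\simeq R_{n-1}(D,\sigma)$, the induction hypothesis allows us
to assume that $v$ is good modulo $t$. Replace $c$ by $tc$. From now on,
every $c$-modification $u$ is good modulo $t$. It follows that, for
$g\in\Sc_0$,
\begin{equation}\label{eq:removet}
t^ig\in\gen u\quad\Longrightarrow\quad gM(u)=gt^iM(u)=0.
\end{equation}

\step{Step 2: Construct two partial solutions.}
By Proposition~\ref{prop:descent} and \eqref{eq:removet}, there is a
$c$-modification $v_0$ with $g_0\in\gen{v_0}$ for some $g_0\in\Sc_0$. If
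$g_0=1$, we are done. Otherwise, Lemma~\ref{lem:fibers} gives a
$c$-modification $u$ that is good modulo $g_0$. Apply
Proposition~\ref{prop:descent} to $(u,g_0c)$. We obtain a
$c$-modification $v_1$ that is good modulo $g_0$ and unimodular over
$\Sc^{-1}R$.

\step{Step 3: Join them by a path.}
Let $s$ be a central variable, and put $u(s)=v_0+s(v_1-v_0)$. Let $M$ be
the quotient of $\Sc^{-1}R[s]$ by the left ideal generated by $u(s)$.
Since $v_1-v_0\in R^2c$, the module $M$ is generated by the class of $c$.
Since $v_0$ and $v_1$ are unimodular over $\Sc^{-1}R$, we have
$M=sM=(1-s)M$. Hence $M$ is also generated by the class of $s(1-s)c$.

Apply Proposition~\ref{prop:descent} over $R[s]$ to
$(u(s),\,s(1-s)c)$. This gives a column
\[
\widetilde u(s)=u(s)+w(s)\,s(1-s)c,\qquad w(s)\in R[s]^2,
\]
whose entries generate a left ideal of $R[s]$ containing $t^ig$ for some
$i\ge0$ and $g\in\Sc_0$. Note that $\widetilde u(0)=v_0$ and
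$\widetilde u(1)=v_1$.

\step{Step 4: Choose a point of the path.}
In the principal ideal domain $Z(A)$, write $g=g'g''$, where $g'$ divides
a power of $g_0$ and $g''$ is coprime to $g_0$. Choose $e\in Z(A)$ with
\[
e\equiv1\pmod{g'},\qquad e\equiv0\pmod{g''}.
\]
Since $e$ is central in $R$, the substitution $s\mapsto e$ is a ring
homomorphism $R[s]\to R$. Thus $v_*=\widetilde u(e)$ is a
$c$-modification of $v$ with $t^ig\in\gen{v_*}$. By \eqref{eq:removet},
$gM(v_*)=0$.

Modulo $g'$, we have $v_*\equiv v_1$. The column $v_1$ is good modulo
every power of $g_0$, and hence modulo $g'$. Modulo $g''$, we have
$v_*\equiv v_0$. The column $v_0$ is good modulo $g''$ because
$g_0\in\gen{v_0}$. Therefore $v_*$ is good modulo both $g'$ and $g''$, and
\[
M(v_*)=g'g''M(v_*)=0.
\]
So $v_*$ is unimodular.
\end{proof}

\section{The polynomial identity case}\label{sec:PI}

For a unimodular column $v$ of length $r$ over $\Lambda$, put
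$P(v)=\{h\in\Lambda^{1\times r}:hv=0\}$. This is a projective left module,
with $P(v)\oplus\Lambda\simeq\Lambda^r$. We will use the following
observation twice. If $r\ge3$ and the first two entries of $v$ generate
$\Lambda$, then elementary row operations turn the third entry into $1$
and clear the others. In that case $P(v)$ is free.

For $\sigma=\id$, the next result is Suslin's theorem \cite{Sus}. We adapt
the usual local-global proof. It uses Quillen's patching theorem in the
following form \cite[Theorem~V.1.6]{Lam}. Let $\Lambda$ be an algebra over
a commutative ring $C$, and let $P'$ be a finitely presented
$\Lambda[s]$-module. If $P'_\fm$ is extended from $\Lambda_\fm$ for every
maximal ideal $\fm$ of $C$, then $P'$ is extended from $\Lambda$.

\begin{proposition}\label{prop:PI}
If $A$ is PI, then $P(v)$ is free for every unimodular column
$v=(f_1,\ldots,f_r)^\tr$ over $R_n$ with $r\ge3$.
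\end{proposition}
\begin{proof}
The division ring $D$ is centrally finite. A nonzero ideal of a prime PI
ring contains a nonzero central element \cite[\S13.6]{MR}. Applying this
to $At$ and taking a homogeneous component gives a central element $dt^q$
with $d\in D^\times$ and $q\ge1$. Then each $\zeta_i=dx_i^q$ is central in
$R=R_n$. Moreover, $\sigma^q$ is inner, so $D$ has finite dimension over
$k_0=Z(D)^\sigma$.

We use induction on $n$, the case $n=0$ being clear. We may assume
$f_1\ne0$. The substitutions
\[
x_i\mapsto x_i+\zeta_n^{N_i}x_n\quad(i<n),\qquad x_n\mapsto x_n,
\]
define an automorphism of $R$ fixing $D$. For sufficiently rapidly
increasing $N_i$, the monomials of $f_1$ acquire distinct degrees in
$x_n$, with leading coefficients in $D^\times$. We may therefore assume
that $f_1$ is monic in $x_n$.

The ring $R_{n-1}$ is a finite module over
$C=k_0[\zeta_1,\ldots,\zeta_{n-1}]$. Fix a maximal ideal $\fm$ of $C$. The
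module $W=R_\fm/R_\fm f_1$ is finite over $C_\fm$. Hence $R_\fm$ acts on
it through a module-finite $C_\fm$-algebra, which is semilocal. In a
semilocal ring, if an element and a left ideal together generate the unit
left ideal, then their sum contains a unit \cite[Chapter~III]{Bass}. It
follows that $W$ is generated by the class of some
$f_2+\sum_{j\ge3}\lambda_jf_j$. By the observation above, $P(v)_\fm$ is
free.

Let $\varphi:R\to R[s]$ fix $R_{n-1}$ and send $x_n$ to $sx_n$. This map
is $C$-linear. The module $P'=P(\varphi(v))$ is obtained from $P(v)$ by
extending scalars along $\varphi$, so every $P'_\fm$ is free. By Quillen's
theorem, $P'$ is extended from $R$. Comparing $s=1$ with $s=0$ gives
\[
P(v)\simeq P(v|_{x_n=0}).
\]
The module on the right is extended from $R_{n-1}$, and it is free by
induction.
\end{proof}

\section{Proofs of main results}\label{sec:proofs}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:sr}}]
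Proposition~\ref{prop:sr} gives $\sr R_n\le2$. For $n\ge1$, the pair
$(x_1,1-x_1^2)$ is unimodular, but $x_1+\lambda(1-x_1^2)$ has positive
degree for every $\lambda\in R_n$. Hence $\sr R_n=2$.

If $D$ is not centrally finite, the pair $(D,\id)$ satisfies the
hypotheses. The ring $D\otimes_{Z(D)}C$ is a directed union of quotients
of the rings $D[x_1,\ldots,x_n]$, which proves the last assertion.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:serre}}]
We first show that $P(v)$ is free for every unimodular
$v=(f_1,\ldots,f_r)^\tr$ with $r\ge3$. If $A$ is PI, this is
Proposition~\ref{prop:PI}. Otherwise, write $\sum_jg_jf_j=1$, and apply
Theorem~\ref{thm:sr} to $(f_1,f_2,\sum_{j\ge3}g_jf_j)^\tr$. We obtain
$\lambda_j,\mu_j\in R_n$ such that
\begin{equation}\label{eq:twoterm}
R_n\Bigl(f_1+\sum_{j\ge3}\lambda_jf_j\Bigr)
+R_n\Bigl(f_2+\sum_{j\ge3}\mu_jf_j\Bigr)=R_n.
\end{equation}
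By the observation at the start of Section~\ref{sec:PI}, $P(v)$ is free.

The ring $R_n$ is an iterated skew polynomial extension of $D$ by
automorphisms, so its finitely generated projective modules are stably
free \cite[\S12.3]{MR}. Let $P$ have rank at least two, and choose $m$
minimal with $P\oplus R_n^m$ free. If $m\ge1$, then
$P\oplus R_n^{m-1}\simeq P(v)$ for a unimodular column $v$ of length at
least three. This module is free, contrary to the choice of $m$. Hence
$P$ is free.
\end{proof}

\begin{proof}[{\bf Proof of Corollary~\ref{cor:null}}]
By the weak Nullstellensatz, (i) says that $v=(f_1,\ldots,f_r)^\tr$ is
unimodular. Thus (ii) implies (i). Conversely, suppose $hv=1$. By
Theorem~\ref{thm:serre}, $P(v)$ is free of rank $r-1$. The row $h$ and a
basis of $P(v)$ form the rows of an invertible matrix $U$ with
$Uv=(1,0,\ldots,0)^\tr$. So $v$ is the first column of $U^{-1}$.

If $A$ is not PI, then (i) implies (iii) by \eqref{eq:twoterm}. The
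converse holds because a common zero of the $f_j$ is a zero of all their
left linear combinations.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:two}}]
Put $k=Z(D)$ and $C=k[x_1,\ldots,x_n]$. Assume (i). Apply
Proposition~\ref{prop:generic}, with $B=Q=D$, to $(f_1,f_2,f_r)$. This
removes $f_r$ without changing $\Max(f_1,\ldots,f_r)$. Repeating the step
proves (ii). Left ideals are finitely generated, and zeros correspond to
certain maximal left ideals, so (ii) also gives the final assertion.
Clearly (ii) implies (iii), with $r=2$.

Now suppose that $[D:k]=d^2<\infty$ and that
$\Max(g_1,\ldots,g_r)=\Max(x_1,\ldots,x_n)$. We show that
\begin{equation}\label{eq:lower}
n\le(r-1)d+1,
\end{equation}
which rules out (iii). Identify $D\otimes_k\bar k$ with $M_d(\bar k)$, and
stack $g_1,\ldots,g_r$ into an $rd\times d$ matrix $G$ over
$\bar k[x_1,\ldots,x_n]$. The $g_i$ have zero constant terms, so $G(0)=0$.
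Every component of the locus where $G$ has rank less than $d$ has
codimension at most $rd-d+1$ \cite{EN}. If \eqref{eq:lower} fails, this
locus contains a point $\xi\ne0$.

Let $\fm\subset C$ be the maximal ideal of $\xi$. The matrices $g_i(\xi)$
kill a common nonzero vector, so the $g_i$ and $\fm$ generate a proper
left ideal of $D[x_1,\ldots,x_n]$. A maximal left ideal containing it
cannot contain all the $x_j$, because $\fm+\sum_jCx_j=C$. This is a
contradiction.
\end{proof}

\section{Specializations and examples}\label{sec:examples}

\subsection{A finite center}
Let $D$ be the division ring of fractions of
$\overline{\mathbb F}_p[u;\phi]$, where $\phi$ is the Frobenius
automorphism. Its center is $\mathbb F_p$. By Theorems~\ref{thm:sr}
and~\ref{thm:serre}, $D[x_1,\ldots,x_n]$ has stable range two, and its
finitely generated projective modules of rank at least two are free. The
specialization in the proof takes place in $D[t]$, whose center
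$\mathbb F_p[t]$ is infinite.

\subsection{Puiseux series}
Let $F$ be the field of complex Puiseux series in $u$. Let $\sigma$ send
$\sum c_qu^q$ to $\sum c_q2^qu^q$. The weak Nullstellensatz holds for
$R_n(F,\sigma)$ for all $n$ \cite[\S9.3]{HTT}. The fixed field is
$\mathbb C$, so $\Zc$ holds. Since $\sigma$ has infinite order,
$F[t;\sigma]$ is not PI. By Corollary~\ref{cor:null}, every finite system
without zeros has two left linear combinations without common zeros. Thus
reduction to two equations also occurs with commutative coefficients.

\subsection{Invertible matrices}
\begin{corollary}
If $D$ is not centrally finite and $r\ge3$, then every matrix in
$\mathrm{GL}_r(D[x_1,\ldots,x_n])$ is a product of elementary matrices and
a matrix $\diag(d,1,\ldots,1)$ with $d\in D^\times$.
\end{corollary}
\begin{proof}
When $\sr\Lambda\le2$ and $r\ge3$, the map
$\mathrm{GL}_r(\Lambda)/\mathrm E_r(\Lambda)\to K_1(\Lambda)$ is bijective
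\cite{Vas69}. Moreover, $K_1(D[x_1,\ldots,x_n])=K_1(D)$ is a quotient of
$D^\times$ \cite[Chapters~V and~XII]{Bass}. Apply Theorem~\ref{thm:sr}.
\end{proof}

\subsection{Why the bounds cannot be improved}
\begin{example}
If $a,b\in D$ do not commute, the column $v=(x+a,y+b)^\tr$ is unimodular
over $D[x,y]$, but $P(v)$ is not free \cite{OS}. Hence the rank bound in
Theorem~\ref{thm:serre} is sharp, and $r\ge3$ is needed in
Corollary~\ref{cor:null}.
\end{example}

\begin{example}
One equation does not suffice in Theorem~\ref{thm:two}. Let $Z(D)$ be
infinite, and let $0\ne g\in D[x,y]$ have zero constant term. By symmetry,
assume that $g$ involves $x$. For some nonzero $\tau\in Z(D)$, the
polynomial $g(x,\tau)$ is nonconstant. Then $g$ and $y-\tau$ lie in a
common maximal left ideal, so $\Max(g)\ne\Max(x,y)$.
\end{example}

\begin{example}[Quaternionic coefficients]
The weak Nullstellensatz holds over the real quaternions \cite{AP}. By
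\eqref{eq:lower} with $d=2$, at least $(n+1)/2$ equations are needed to
define the origin in $n$ central variables. For $n=3$, this bound is
attained by $x_1-ix_3$ and $x_2-jx_3$. Indeed, at a common zero
$(a_1,a_2,a_3)$ with $a_3\ne0$, the elements $i=a_1a_3^{-1}$ and
$j=a_2a_3^{-1}$ would commute. Theorem~\ref{thm:two} shows that, once $D$
is infinite-dimensional over an infinite center, two such linear equations
define the origin for every $n\ge2$.
\end{example}

\end{document}
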